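\documentclass[11pt]{amsart}
\usepackage{latexsym, amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\vep}{\varepsilon}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\gO}{\mathrm{O}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\CSp}{\mathrm{CSp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GU}{\mathrm{U}}
\newcommand{\bSO}{\mathbf{SO}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
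\newcommand{\sQ}{\mathsf{Q}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\numberwithin{equation}{section}

\begin{document}

\title[Schur indices of finite symplectic and orthogonal groups]{Schur indices of finite symplectic and orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that for $q$ a power of $2$, each complex irreducible representation of $\Sp(2n,\F_q)$ can be written over the field generated by its character values, so that all Schur indices over $\Q$ are $1$. The same holds for $\SO(2n+1,\F_q)$ and $\gO^{\pm}(2n,\F_q)$ for every prime power $q$. For odd $q$, we give a formula for the Brauer class of every irreducible character of $\Sp(2n,\F_q)$.
\end{abstract}

\maketitle

\section{Introduction}

Gow \cite{Gow85} computed the Frobenius-Schur indicators of $\Sp(2n,\F_q)$ for odd $q$, and showed that for such $q$ all indicators of $\SO(2n+1,\F_q)$ and $\gO^{\pm}(2n,\F_q)$ are $1$. For even $q$, Vinroot proved that all indicators are $1$ for $\Sp(2n,\F_q)$ in \cite{V17}, and for $\gO^{\pm}(2n,\F_q)$ in \cite{V18}. These results give the local Schur indices at the infinite places. They leave open whether a representation can be written over its character field, which also depends on the finite places.

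As far as we know, the Schur indices over $\Q$ of these groups have been found only for special characters or in small rank. Gelfand-Graev characters give information on regular and semisimple characters, see Ohmori \cite{Oh88}, and Lusztig \cite{Lu02} treated the unipotent characters. For odd $q$, the case of $\Sp(2,\F_q)$ is due to Janusz \cite{Ja74}, and that of $\Sp(4,\F_q)$ to Przygocki \cite{Pr82} and Ohmori \cite{Oh04}.

Here we treat all irreducible characters of $\Sp(2n,\F_q)$, for all $n$ and $q$. We show in Theorem \ref{main1} that when $q$ is even, every $\chi\in\Irr(\Sp(2n,\F_q))$ is afforded by a representation over $\Q(\chi)$. Since $\Q(\chi)$ is a real field, this strengthens the main theorem of \cite{V17}, and the field cannot be made smaller. Theorems \ref{main1} and \ref{main2} give the same conclusion for $\SO(2n+1,\F_q)$ and $\gO^{\pm}(2n,\F_q)$, for any $q$. The statement fails for $\Sp(2n,\F_q)$ when $q$ is a power of an odd prime $p$, and Theorem \ref{main3} measures the failure exactly. The class of $\chi$ in the Brauer group of $K=\Q(\chi)$ is
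$$ [\chi]=\big(c_\chi,\,(-1)^{(q-1)/2}q\big)_K\cdot[\HH_p\otimes K]^{\delta}, $$
where $\chi(-1)=(-1)^{\delta}\chi(1)$, $\HH_p$ is the rational quaternion algebra ramified at $p$ and $\infty$, and $c_\chi$ is either $1$ or the square of a value of an extension of $\chi$.

The proof looks for $\chi$ with odd multiplicity in a representation whose field of definition is under control. Deligne-Lusztig characters do not suffice for this, since a character of a torus usually generates a larger field than $\Q(\chi)$. For $\SO(2n+1,\F_q)$ we therefore split the semisimple label of $\chi$ into two parts, and combine the following facts.
\begin{enumerate}
\item[(i)] A character with indicator $1$ which has odd multiplicity in the cohomology of a variety over $\bar\F_p$ has Schur index $1$ (Proposition \ref{Lef}).
\item[(ii)] The part of the label with eigenvalues $\pm1$ can be removed by Lusztig induction from a rational character, with multiplicity $\pm 1$ (Lemma \ref{unip}).
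\item[(iii)] The rest can be removed by Harish-Chandra induction and restriction to the orthogonal group of a hyperplane, with multiplicity $1$ at each step (Proposition \ref{generic}).
\end{enumerate}
Section \ref{Prelim} contains the preliminaries and (i). In Section \ref{Restrict} we prove a restriction formula for Deligne-Lusztig characters, which is applied in Section \ref{Chars}, and the main theorems are obtained in Section \ref{Main}.

Several of the ideas have earlier sources. Combining odd multiplicities in $\ell$-adic cohomology with the Hasse principle is Lusztig's method \cite{Lu02}, and Ohmori \cite{Oh10} studied cuspidal unipotent characters by crystalline cohomology. The restriction formula is a form of Reeder's \cite{Re07}, and we give a geometric proof which applies to every $q$, including even $q$. Step (iii) is modelled on the descents of Liu and Wang \cite{LW19, Wa21}, and the passage from orthogonal to symplectic groups uses the eta correspondence of Gurevich and Howe \cite{GH16}. The theorems of Gow and Vinroot are used, not reproved. We do not determine the Schur indices of the subgroups $\SO^{\pm}(2n,\F_q)$, or of unitary or spin groups.

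\section{Preliminaries}\label{Prelim}

\subsection{Schur indices}

Let $A$ be a finite group and $\chi\in\Irr(A)$. We write $\vep(\chi)$ for the Frobenius-Schur indicator, $[\chi]\in\Br(\Q(\chi))$ for the class of the corresponding simple component of $\Q A$, and $m(\chi)$ for the Schur index over $\Q$. We use the following standard facts, see \cite[Chapter 10]{Isaacs}.

The Schur index of $\chi$ over a field $K$ divides the multiplicity of $\chi$ in any $KA$-module. If $\chi$ is real-valued then $m(\chi)\le 2$, by the Brauer-Speiser theorem. An index equal to $2$ is unchanged by an extension of $\Q(\chi)$ of odd degree. Finally, $m(\chi)=1$ if all local indices are $1$, by the Hasse principle.

Throughout, $q$ is a power of a prime $p$. The results of \cite[Theorems 1 and 2]{Gow85} and \cite{V17, V18} combine as follows. Recall that $\SO(2n+1,\F_q)\cong\Sp(2n,\F_q)$ for even $q$.

\begin{theorem}[Gow, Vinroot]\label{GV}
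For any $q$, every irreducible character $\chi$ of $\SO(2n+1,\F_q)$ or $\gO^{\pm}(2n,\F_q)$ has $\vep(\chi)=1$.
\end{theorem}

\subsection{Lefschetz characters}

If $A$ acts on a quasi-projective variety $Y$ over $k=\bar\F_p$, its \emph{Lefschetz character} is the character of $\sum_i(-1)^iH^i_c(Y,\Q_\ell)$, where $\ell\ne p$. It is additive over $A$-stable stratifications, and is unchanged by equivariant bijective morphisms.

\begin{proposition}\label{Lef}
Suppose that $\chi\in\Irr(A)$ has $\vep(\chi)=1$, and has odd multiplicity in the Lefschetz character of $Y$. Then $m(\chi)=1$.
\end{proposition}

\begin{proof}
Let $Z$ be a smooth connected projective variety with an action of a finite group $\tilde A$, let $N\lhd\tilde A$, and let a subgroup $A_1\le A$ map onto $\tilde A/N$. We call the character $\Ind_{A_1}^A H^w(Z,\Q_\ell)^N$ \emph{pure of weight $w$}.

We first show, by induction on $\dim Y$, that the Lefschetz character of $Y$ is a $\Z$-linear combination of pure characters. By additivity we may assume that $Y$ is irreducible and that the action is faithful. By de Jong's theorem \cite[Theorem 7.3]{dJ96}, there are $Z$ and $\tilde A$ as above, a surjection $\tilde A\to A$ with kernel $N$, and an equivariant generically finite dominant rational map from $Z$ to $Y$, such that $k(Z)^{\tilde A}$ is purely inseparable over $k(Y)^A$. Then $k(Z)^N$ is purely inseparable over $k(Y)$. So a dense $A$-stable open subset of $Z/N$ maps bijectively to one of $Y$, and the induction hypothesis applies to the complements.

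Thus $\chi$ has odd multiplicity in a pure character $\alpha$, of weight $w$ say. By the hard Lefschetz theorem \cite{De80} we may assume $w\le\dim Z$. By Katz and Messing \cite{KM74}, the character $\alpha$ is rational-valued and independent of $\ell$, it is also obtained from crystalline cohomology, and hard Lefschetz holds in that theory too. In each theory, an $\tilde A$-invariant ample class gives the module affording $\alpha$ a perfect invariant $(-1)^w$-symmetric pairing. An irreducible character with indicator $1$ has even multiplicity in a symplectic module, so $w$ is even.

We have $m(\chi)\le2$. The local indices are $1$ at the real places since $\vep(\chi)=1$, and at the places above $\ell\ne p$ since $\alpha$ is afforded over $\Q_\ell$. For the places above $p$, let $(D,\Phi)$ be the isocrystal over $W(k)[1/p]$ which affords $\alpha$, and let $D=\bigoplus D_t$ be its slope decomposition, which is $A$-stable. The pairing makes $D_t$ dual to $D_{w-t}$. As $\chi$ is self-dual, it has the same multiplicity in both, and so it has odd multiplicity in $D_{w/2}$. Since $w/2$ is an integer, the Dieudonn\'e-Manin theorem shows that $\{x\in D \mid \Phi x=p^{w/2}x\}$ is an $A$-stable $\Q_p$-form of $D_{w/2}$. So the local indices above $p$ are also $1$.
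\end{proof}

\subsection{Orthogonal groups and their tori}\label{tori}

Let $V$ be a space over $\F_q$ with a quadratic form $\sQ$ and polar form $(\,,)$. We call $V$ \emph{nondegenerate} if the polar form has radical $0$, or if $q$ is even and the radical is a line on which $\sQ\neq0$. We write $\gO(V)$ for the finite isometry group, $\bSO(V)$ for the connected algebraic group with Frobenius map $F$, and $\SO(V)=\bSO(V)^F$. In general $G=\bG^F$, and $\epsilon_{\bG}$ is $-1$ raised to the $\F_q$-rank of $\bG$. We use the Deligne-Lusztig theory of \cite{DL76, DM91}.

Call a cocharacter of $\bSO(V)$ \emph{elementary} if it has weights $1$ and $-1$ on two singular lines spanning a hyperbolic plane of $V\otimes\bar\F_q$, and is trivial on the orthogonal complement. Its image is an \emph{elementary torus}. For an $F$-stable maximal torus $\bT$, let $I(\bT)$ be the set of its $2\dim\bT$ elementary cocharacters. Inversion and $F$ permute $I(\bT)$, the latter through its action on the lines.

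A character $\theta$ of $T$ corresponds to an element $s$ of the dual torus, and each $e\in I(\bT)$ is a character of that torus. We call the elements $\theta[e]=e(s)\in\bar\F_q^\times$ the \emph{eigenvalues} of $\theta$. They determine $\theta$, and satisfy $\theta[e^{-1}]=\theta[e]^{-1}$ and $\theta[e]=\theta[Fe]^q$. If $\bT$ splits over $\F_{q^m}$, then $\theta[e]=1$ exactly when $\theta$ is trivial on the norms $\prod_{j=1}^mF^j(e(c))$ for $c\in\F_{q^m}^\times$, see \cite[Section 5]{DL76}.

\section{Restriction of Deligne-Lusztig characters}\label{Restrict}

In this section $W$ is a nondegenerate hyperplane of $V$. We put $\bG=\bSO(V)$, and identify $\bH=\bSO(W)$ with the identity component of the stabilizer of $W$ in $\bG$. Let $\bT\subset\bG$ and $\bS\subset\bH$ be $F$-stable maximal tori, and let $\theta\in\Irr(T)$ and $\eta\in\Irr(S)$.

\subsection{Orbits on flags}

Let $\cB$ be the flag variety of $\hat\bG=\bG\times\bH$, on which $\bH$ acts diagonally.

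\begin{lemma}\label{orbits}
There is an open $\bH$-orbit $\cO\subset\cB$ with trivial stabilizers, and every point outside $\cO$ is fixed by an elementary torus of $\bH$.
\end{lemma}

\begin{proof}
We work over $\bar\F_q$. Since $\dim\cB=\dim\bH$, an orbit with trivial stabilizers is open. If $\dim V\le2$, then $\cB$ is a point and $\bH$ is trivial. Otherwise a point of $\cB$ consists of a singular line $D\subset V$, a Borel subgroup of $\bSO(D^\perp/D)$, and a Borel subgroup $\bB$ of $\bH$.

Suppose $D\subset W$. The stabilizer of $D$ in $\bB$ contains a maximal torus of $\bH$, and hence an elementary torus having $D$ as one of its two lines. This torus acts trivially on $D^\perp/D$, so it fixes the point.

By Witt's theorem, $\bH$ is transitive on the singular lines $D\not\subset W$. The stabilizer of such a line is $\bSO(W')$, where $W'=W\cap D^\perp\cong D^\perp/D$ is a nondegenerate hyperplane of $W$. The remaining points are therefore covered by induction, applied to $W'\subset W$.
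\end{proof}

Since there is an open orbit, $\bH$ has only finitely many orbits on $\cB$, by \cite{Kn95}.

\subsection{The disjoint case}

\begin{lemma}\label{disjoint}
If $\eta$ has no eigenvalue $1$, then $\langle R_T^G({\bf 1}),R_S^H(\eta)\rangle_H=\epsilon_{\bG}\epsilon_{\bT}\epsilon_{\bH}\epsilon_{\bS}$.
\end{lemma}

\begin{proof}
Put $\hat\bT=\bT\times\bS$ and $\hat\theta={\bf 1}\otimes\eta^{-1}$. Choose a minimal gallery $\bB_0,\ldots,\bB_l=F(\bB_0)$ of Borel subgroups of $\hat\bG$ containing $\hat\bT$, with unipotent radicals $\bU_i$. The product of signs in the statement is $(-1)^l$.

Call a sequence $y_i=g_i\bU_i\in\hat\bG/\bU_i$, $0\le i\le l$, a \emph{chain} if $g_{i-1}^{-1}g_i\in\bU_{i-1}\bU_i$ for $i\geq 1$. The chains with $y_l=F(y_0)$ form the Deligne-Lusztig variety $Y$ of $\hat\bT$, with $\hat G$ acting on the left and $\hat T$ on the right. The inner product is the Euler characteristic of the $\hat\theta$-part of $H_c^*(H\backslash Y)$. We stratify $Y$ by the $\bH$-orbits of the points $b_i=g_i\bB_ig_i^{-1}\in\cB$.

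First let $Z$ be a stratum with some $b_i\notin\cO$. We show that it contributes $0$, adapting the proof of \cite[Theorem 6.2]{DL76}. The shift $(y_0,\ldots,y_l)\mapsto(y_1,\ldots,y_l,F(y_1))$ is an equivariant bijective morphism onto the variety defined by the shifted gallery. As minimality of the gallery plays no role in this step, we may assume $b_0\notin\cO$. By Lemma \ref{orbits}, there are $x\in\hat\bG$ with $x\bB_0x^{-1}$ in the orbit of $b_0$, and an elementary cocharacter $e$ of $\bH$, such that $e'=x^{-1}ex$ takes values in $\hat\bT$. Put
$$\tilde Z=\{(h,t,y)\in\bH\times\hat\bT\times Z \mid y_0=hxt\bU_0\},$$
with $H$ acting on $h$ and $y$, and $\hat T$ acting on $t$ and $y$.

It is enough to show that the $\hat\theta$-part of $H^*_c(\tilde Z)^H$ is zero. Indeed, up to a bijective morphism, $Z$ is the quotient of $\tilde Z$ by a free action of the stabilizer $\bK$ of $x\bU_0$ in $\bH\times\hat\bT$, and this action commutes with $H\times\hat T$. So $H_c^*(Z)$ is a summand of $H_c^*(\tilde Z/\bK^\circ)$. The direct images along the $\bK^\circ$-torsor $\tilde Z\to\tilde Z/\bK^\circ$ are constant sheaves, so the top nonzero degree of any isotypic part of $H_c^*(\tilde Z/\bK^\circ)$ survives in the Leray spectral sequence.

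Set $a=h^{-1}F(h)$ and $z_i=h^{-1}y_it^{-1}$. By Lang's theorem, $H\backslash\tilde Z$ consists of the triples $(a,t,z)$, where $a\in\bH$, $t\in\hat\bT$, and $z$ is a chain in the prescribed orbits with
$$z_0=x\bU_0,\qquad z_l=aF(x)F(t)t^{-1}\bU_l.$$
Here $\hat T$ acts only on $t$. Let $\hat\bT$ split over $\F_{q^m}$, and put $N(c)=\prod_{j=1}^mF^j(e'(c))$. Then $F(N(c))N(c)^{-1}=F(e'(c^{q^m-1}))$, so $\Gm$ acts on $H\backslash\tilde Z$ by
$$c\cdot(a,t,z)=\big(aF(e(c^{q^m-1}))^{-1},\,tN(c),\,z\big).$$
A connected group acts trivially on cohomology, and $c\in\F_{q^m}^\times$ acts as the element $N(c)$ of $\hat T$. The $\bS$-component of $e'$ is elementary, so $\hat\theta$ is nontrivial on these elements. Hence the $\hat\theta$-part vanishes.

Now let $Y^\circ$ be the stratum with all $b_i\in\cO$, and let $X^\circ=Y^\circ/\hat T$. The $p'$-group $\hat T$ acts freely on $H\backslash Y^\circ$. By \cite[Theorem 3.2]{DL76}, the contribution of $Y^\circ$ is thus the Euler characteristic of $H\backslash X^\circ$.

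Fix $b\in\cO^F$. Let $s_i$ be the simple reflection giving the relative position of $\bB_{i-1}$ and $\bB_i$, let $P_i\subset\cB$ be the projective line of type $s_i$ through $b$, and let $\bA_i$ be its stabilizer in $\bH$. Then $\bA_i$ is simply transitive on $P_i\cap\cO$, so it is connected of dimension $1$. It is affine, so $P_i\not\subset\cO$, and Lemma \ref{orbits} shows that $\bA_i$ contains a nontrivial torus. Thus $\bA_i\cong\Gm$. The points of $X^\circ$ are given uniquely by
$$b_i=ha_1\cdots a_ib,\qquad h\in\bH,\quad a_i\in\bA_i\setminus\{1\},\quad h^{-1}F(h)=a_1\cdots a_l.$$
So $H\backslash X^\circ$ has the same Euler characteristic as $(\Gm\setminus\{1\})^l$, which is $(-1)^l$.
\end{proof}

\subsection{A multiplicity formula}

For $J\subset I(\bS)$ stable under $F$ and inversion, let $\bS_J$ be the subtorus it generates. A \emph{matching} is an injection $f:J\to I(\bT)$ which commutes with $F$ and inversion. It defines an embedding $f:\bS_J\to\bT$. We call $f$ \emph{compatible} if $\theta[f(e)]=\eta[e]$ for all $e\in J$, that is, if $\theta\circ f=\eta$ on $S_J$. Let $o(f)=\pm1$ be the type of the even-dimensional subspace of $W$ moved by $\bS_J$.

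\begin{proposition}\label{matching}
If $\eta$ has no eigenvalue $1$, then for any $\theta$,
$$\big\langle \epsilon_{\bG}\epsilon_{\bT}R_T^G(\theta),\ \epsilon_{\bH}\epsilon_{\bS}R_S^H(\eta)\big\rangle_H=\sum_{f \text{ compatible}}o(f).$$
\end{proposition}

\begin{proof}
Let $f$ be a matching with domain $J$. Let $V_f\supset W_f$ be the fixed spaces of $\bS_J$, and put $\bG_f=\bSO(V_f)$ and $\bH_f=\bSO(W_f)$. Since $V_f\ne0$, the embedding $f$ is given by conjugation by an element of $\bG$. The centralizer $C_{\bG}(\bS_J)=\bS_J\times\bG_f$ is connected. So by Lang's theorem, the $g\in G$ with $f(s)=g^{-1}sg$ on $\bS_J$ form one coset of $S_J\times G_f$. For such $g$, write $g\bT g^{-1}=\bS_J\times\bT_f$ and $\bS=\bS_J\times\bS_f$. Using Green functions, define
$$u(f)=\frac1{|H_f|}\sum_{v\in H_f\text{ unipotent}}Q^{G_f}_{T_f}(v)\,Q^{H_f}_{S_f}(v).$$

The character formula \cite[Theorem 4.2]{DL76} gives
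\begin{equation}\label{charform}
\langle R_T^G(\theta),R_S^H(\eta)\rangle_H=\sum_{s\in S}\frac{\overline{\eta(s)}}{|C^\circ_{\bH}(s)^F|}\sum_{v}Q_S^{C^\circ_{\bH}(s)^F}(v)\,R_T^G(\theta)(sv),
\end{equation}
where $v$ runs over the unipotent elements of $C^\circ_{\bH}(s)^F$. Fix $s$, and let $J$ be minimal with $s\in\bS_J$. Let $V_1\supset W_1$ be the fixed spaces of $s$. Then $C^\circ_{\bG}(s)=\bM\times\bSO(V_1)$ and $C^\circ_{\bH}(s)=\bM\times\bSO(W_1)$, for one and the same group $\bM$, which has $\bS_J$ as a maximal torus.

We expand $R_T^G(\theta)(sv)$ by the character formula, as a sum over the $g\in G$ with $s\in g\bT g^{-1}$. We then apply the orthogonality of Green functions \cite[Theorem 6.9]{DL76} to the factor $\bM$. The term of \eqref{charform} indexed by $s$ becomes
$$\frac{\overline{\eta(s)}}{|\SO(V_1)||S_J|^2}\sum_{g\in G,\ \bS_J\subset g\bT g^{-1}}\theta(g^{-1}sg)\,u(f_g)=\frac{\overline{\eta(s)}}{|S_J|}\sum_{f:J\to I(\bT)}\theta(f(s))\,u(f),$$
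where $f_g$ is the matching defined by $g$.

Now $S_J=\prod_bS_b$, where $b$ runs over the orbits of $F$ and inversion on $J$. The elements $s$ giving $J$ are those with every component nontrivial. Summing over them yields
$$\langle R_T^G(\theta),R_S^H(\eta)\rangle_H=\sum_fu(f)\prod_{b}\big(\delta_b(f)-|S_b|^{-1}\big),$$
where $b$ runs over the orbits in the domain of $f$, and $\delta_b(f)$ is $1$ if $\theta\circ f=\eta$ on $S_b$ and is $0$ otherwise. Expanding the products, we obtain
\begin{equation}\label{expand}
\langle R_T^G(\theta),R_S^H(\eta)\rangle_H=\sum_{f\text{ compatible}}c(f),\qquad c(f)=\sum_{f'\supset f}u(f')\prod_{b}\big(-|S_b|^{-1}\big),
\end{equation}
with the last product over the orbits in the domain of $f'$ but not of $f$.

The extensions of $f$ are just the matchings for the tori $\bT_f\subset\bG_f$ and $\bS_f\subset\bH_f$. Apply \eqref{expand} to these tori, with the characters ${\bf 1}$ and $\eta|_{S_f}$. Only the empty matching is then compatible, so Lemma \ref{disjoint} gives
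$$c(f)=\epsilon_{\bG_f}\epsilon_{\bT_f}\epsilon_{\bH_f}\epsilon_{\bS_f}.$$
Clearly $\epsilon_{\bT_f}\epsilon_{\bS_f}=\epsilon_{\bT}\epsilon_{\bS}$. Removing a subspace of dimension $2r$ lowers the $\F_q$-rank of the odd-dimensional group by $r$. It lowers that of the even-dimensional group by $r$ if the subspace has type $+$, and by $r\pm1$ otherwise. Hence $\epsilon_{\bG_f}\epsilon_{\bH_f}=o(f)\epsilon_{\bG}\epsilon_{\bH}$, and the formula follows.
\end{proof}

\section{Two families of characters}\label{Chars}

\subsection{Characters without eigenvalue $\pm1$}

Let $\cA$ be the set of orbits of the maps $\alpha\mapsto\alpha^q$ and $\alpha\mapsto\alpha^{-1}$ on $\bar\F_q^\times\setminus\{\pm1\}$, and write $|a|=2d_a$ for $a\in\cA$. Let $\lambda=(\lambda_a)_{a\in\cA}$ be a family of partitions, almost all empty. Put $m_a=|\lambda_a|$ and $|\lambda|=\sum d_am_a$.

Take $\bH=\bSO(W)$, where $\dim W=2|\lambda|+e$ with $e\in\{0,1\}$. Let $s$ be a semisimple element of the dual group in which each $\alpha\in a$ is an eigenvalue of multiplicity $m_a$. Its centralizer is a Levi subgroup, whose finite group is a product of factors $\GL(m_a,\F_{q^{d_a}})$ or $\GU(m_a,\F_{q^{d_a}})$. If $e=0$, the type of $W$ must be $\prod(-1)^{m_a}$, taken over the unitary factors.

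The maximal tori of this centralizer, and so the pairs $(\bS_\rho,\eta_\rho)$ in the series of $s$, are labelled by families $\rho$ of partitions $\rho_a$ of $m_a$. Concretely, the stabilizer of $\alpha\in a$ in $\langle F\rangle\times\{\pm1\}\cong \Z\times\Z/2$ is infinite cyclic. Its generator permutes the elements of $I(\bS_\rho)$ having eigenvalue $\alpha$, with cycle type $\rho_a$. Writing $\varphi^{\lambda_a}$ for the characters of symmetric groups and $z_{\rho_a}$ for their centralizer orders, define
$$\chi_\lambda=\sum_\rho\prod_a\frac{\varphi^{\lambda_a}(\rho_a)}{z_{\rho_a}}\cdot\epsilon_{\bH}\epsilon_{\bS_\rho}R_{S_\rho}^H(\eta_\rho).$$
Up to a constant sign, $\epsilon_{\bS_\rho}$ is the product of the signs of the cycle types $\rho_a$. So by \cite{LS77} and \cite[Theorem 13.25]{DM91}, the $\chi_\lambda$ are, up to sign, exactly the irreducible characters in the series of $s$.

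If $e=1$, let $\xi^1_\lambda$ be the irreducible character $\pm\chi_\lambda$ of $\SO(W)$. If $e=0$ and $W\ne0$, there are two choices for the class of $s$, interchanged by $\gO(W)$. Then $\pm\chi_\lambda$ induces to an irreducible character $\xi^0_\lambda$ of $\gO(W)$, which does not depend on the choice. If $W=0$ we take $\xi_\lambda^0={\bf 1}$.

A Galois automorphism acts on $R_S^H(\eta)$ through $\eta$. It therefore acts on the characters $\xi^e_\lambda$ through a permutation of $\cA$ which does not depend on $e$. Let $\lambda^-$ be obtained by deleting the first row of each $\lambda_a$. It follows that
\begin{equation}\label{fields}
\Q(\xi^{1-e}_{\lambda^-})\subset\Q(\xi^e_\lambda).
\end{equation}

\begin{proposition}\label{generic}
We have $m(\xi^e_\lambda)=1$ for all $\lambda$ and $e$.
\end{proposition}

\begin{proof}
We use induction on $|\lambda|$, the case $|\lambda|=0$ being trivial. Let $V'$ be the space belonging to $\xi^{1-e}_{\lambda^-}$, and let $V$ be the orthogonal sum of $V'$ and $k=|\lambda|-|\lambda^-|+e$ hyperbolic planes. Then $\dim V=\dim W+1$, and after rescaling its form we may regard $W$ as a hyperplane of $V$. Let $\pi$ be the Harish-Chandra induction of ${\bf 1}\otimes\chi_{\lambda^-}$ from $\GL(1,\F_q)^k\times\SO(V')$ to $\SO(V)$. We claim that
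\begin{equation}\label{multone}
\langle\pi,\chi_\lambda\rangle_{\SO(W)}=\pm1.
\end{equation}

Expand both sides in Deligne-Lusztig characters and apply Proposition \ref{matching}. The split factors are never matched, since they have eigenvalue $1$. A compatible matching thus consists, for each $a$, of an isomorphism from a union of cycles of one permutation, of type $\rho_a$, to a union of cycles of another, of type $\tau_a$.

We use the symmetric functions of \cite[Chapter I]{Mac95}, and put $h=\sum_{i\ge0}h_i$. If $n_i$ denotes the number of parts equal to $i$, the number of such isomorphisms with matched cycle type $\nu$ is
$$z_\nu\prod_i\binom{n_i(\rho_a)}{n_i(\nu)}\binom{n_i(\tau_a)}{n_i(\nu)}=z_\nu^{-1}\langle p_{\rho_a},p_\nu h\rangle\langle p_{\tau_a},p_\nu h\rangle.$$
They contribute a factor $\sigma_a^{|\nu|}$ to $o(f)$, where $\sigma_a=-1$ for a unitary factor and $\sigma_a=1$ otherwise. Since $\sum_{|\nu|=j}z_\nu^{-1}p_\nu\otimes p_\nu=\sum_{|\nu|=j}s_\nu\otimes s_\nu$, we find
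$$\langle\pi,\chi_\lambda\rangle_{\SO(W)}=\prod_a\sum_\nu\sigma_a^{|\nu|}\langle s_{\lambda_a},s_\nu h\rangle\langle s_{\lambda_a^-},s_\nu h\rangle.$$
By Pieri's rule, the first inner product vanishes unless $\nu\supset\lambda_a^-$, and the second vanishes unless $\nu\subset\lambda_a^-$. Both equal $1$ for $\nu=\lambda_a^-$, which proves \eqref{multone}.

Let $K=\Q(\xi^e_\lambda)$. By \eqref{fields} and induction, $\xi^{1-e}_{\lambda^-}$ is afforded over $K$. If $e=0$, then $\pm\pi$ is afforded over $K$. By \eqref{multone} and Frobenius reciprocity, its restriction to $\gO(W)\le\SO(V)$ contains $\xi^0_\lambda$ once.

If $e=1$, then $\pm\Ind_{\SO(V)}^{\gO(V)}\pi$ is afforded over $K$, since it is induced from the inflation of $\xi^0_{\lambda^-}$ to the stabilizer of a singular flag in $\gO(V)$. Let $r\in\gO(V)\setminus\SO(V)$ be the reflection fixing $W$. The restriction of this character to $\SO(W)\times\langle r\rangle$ is induced from $\pm\pi|_{\SO(W)}$, so it contains $\xi^1_\lambda\otimes{\bf 1}$ once. In both cases $m(\xi^e_\lambda)=1$.
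\end{proof}

\subsection{Unipotent characters}

For cuspidal characters, the next lemma is the parity property used by Lusztig in \cite{Lu02}.

\begin{lemma}\label{unip}
Let $\psi$ be a unipotent character of $\Sp(2m,\F_q)$. There are an $F$-stable Levi subgroup $\bM$ with $M=\GL(r,\F_q)\times T$, where $T$ is a torus, and a unipotent character $\nu$ of $\GL(r,\F_q)$, such that $\langle R_M(\nu\otimes{\bf 1}),\psi\rangle=\pm1$.
\end{lemma}

\begin{proof}
The character $\psi$ lies in the Harish-Chandra series of the cuspidal unipotent character $\psi_k$ of $\Sp(2(k^2+k),\F_q)$, for some $k\geq 0$. It is labelled there by a bipartition $(\alpha,\beta)$ of $r=m-k^2-k$. By the comparison theorem of Howlett and Lehrer \cite{HL83}, the Harish-Chandra restriction of $\psi$ to $\GL(r,\F_q)\times\Sp(2(k^2+k),\F_q)$ is $\sum_\nu c^\nu_{\alpha\beta}\,\nu\otimes\psi_k$, with Littlewood-Richardson coefficients. Take $\nu=\alpha+\beta$, whose coefficient is $1$.

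It remains to find $T$ with $\langle R_T({\bf 1}),\psi_k\rangle=\pm1$. By Asai's formula \cite[Section 4.6]{GM20}, Lusztig restriction to $\GU(1,\F_{q^d})\times\Sp$ removes the $d$-cohooks of a symbol, with signs. The symbol $(\{0,1,\ldots,2k\},\emptyset)$ of $\psi_k$ has exactly one $2k$-cohook, and its removal gives the symbol of $\psi_{k-1}$. So $T=\prod_{i=1}^k\GU(1,\F_{q^{2i}})$ has the required property.
\end{proof}

\section{Main Results}\label{Main}

\begin{theorem}\label{main1}
For any prime power $q$, every $\chi\in\Irr(\SO(2n+1,\F_q))$ has $m(\chi)=1$. In particular, if $q$ is a power of $2$, then every irreducible character $\chi$ of $\Sp(2n,\F_q)$ is afforded by a representation over $\Q(\chi)$.
\end{theorem}

\begin{proof}
Let $G=\SO(2n+1,\F_q)$. The algebraic group has connected center, so by \cite[Theorem 4.23]{Lu84}, $\chi$ has a Jordan label $(s,\psi)$. Here $s\in\Sp(2n,\F_q)$ is semisimple, $\psi$ is a unipotent character of its centralizer $C$, and
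\begin{equation}\label{jordan}
\langle R_T^G(\theta),\chi\rangle=\pm\langle R_{T^*}^C({\bf 1}),\psi\rangle
\end{equation}
whenever $(\bT,\theta)$ is dual to $(\bT^*,s)$. The sign depends only on $s$.

Write $C=\Sp(2n_+,\F_q)\times\Sp(2n_-,\F_q)\times C_1$, according to the eigenvalue $1$, the eigenvalue $-1$, and the other eigenvalues, with $n_-=0$ if $q$ is even. Write $\psi=\psi_+\otimes\psi_-\otimes\psi_1$ accordingly. Put $G_1=\SO(2n_1+1,\F_q)$, where $n_1=n-n_+-n_-$. The third components of $s$ and $\psi$ label a character $\xi=\xi^1_\lambda$ of $G_1$.

Choose $(M_\pm,\nu_\pm)$ for $\psi_\pm$ as in Lemma \ref{unip}. By duality, $G$ has a Levi subgroup $L\cong M_+\times M_-\times G_1$. Let $\phi$ be the character of $M_+\times M_-$ given by $\nu_+\otimes{\bf 1}$ on $M_+$, and on $M_-$ by $\nu_-\otimes{\bf 1}$ times the quadratic character dual to $-1$. The unipotent characters of $\GL(r,\F_q)$ are integral combinations of permutation characters, so $\phi$ is afforded over $\Q$.

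Both $\phi$ and $\xi$ are linear combinations of Deligne-Lusztig characters, and so is $\psi_1$. Hence transitivity of Lusztig induction and \eqref{jordan} give
$$\langle R_L^G(\phi\otimes\xi),\chi\rangle=\pm\langle R_{M_+}(\nu_+\otimes{\bf 1}),\psi_+\rangle\,\langle R_{M_-}(\nu_-\otimes{\bf 1}),\psi_-\rangle=\pm1.$$
The same computation gives $0$ if $\xi$ is replaced by any other character $\xi^1_{\lambda'}$ of $G_1$. Since $R_L^G$ commutes with Galois automorphisms, it follows that $\Q(\xi)\subset\Q(\chi)$.

By Theorem \ref{GV}, the character $\chi\otimes\phi\otimes\xi$ of $G\times L$ has indicator $1$. We have just shown that it has multiplicity $\pm1$ in the Lefschetz character of the variety defining $R_L^G$. By Proposition \ref{Lef}, it is afforded by a module $P$ over $\Q(\chi)$. By Proposition \ref{generic}, $\phi\otimes\xi$ is afforded by a module $P'$ over $\Q(\chi)$. Then $\mathrm{Hom}_L(P',P)$ affords $\chi$ over $\Q(\chi)$.
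\end{proof}

The even-dimensional case now follows from a parity argument with Mackey's formula. For $x$ singular and $v\in x^\perp$, recall the Eichler transformation
$$E(x,v):w\mapsto w+(w,x)v-(w,v)x-\sQ(v)(w,x)x.$$

\begin{theorem}\label{main2}
For any prime power $q$, every $\chi\in\Irr(\gO^{\pm}(2n,\F_q))$ has $m(\chi)=1$.
\end{theorem}

\begin{proof}
Call a finite group \emph{split} if all its irreducible characters have Schur index $1$. By Theorem \ref{main1}, the direct product of a group $\SO(2j+1,\F_q)$ with an elementary abelian $2$-group is split. This includes $\gO(V)$ for odd-dimensional $V$, and the stabilizer of a nonsingular vector in an even-dimensional orthogonal group.

We use induction on $n$. Let $\dim W=2n>0$, and suppose $\chi\in\Irr(\gO(W))$ has $m(\chi)\neq 1$. Then $m(\chi)=2$ by Theorem \ref{GV}. Take a large cyclotomic field $\mathbb{E}$, and let $K$ be the fixed field of a Sylow $2$-subgroup $\Gamma$ of $\Gal(\mathbb{E}/\Q(\chi))$. The Schur index of $\chi$ over $K$ is still $2$.

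Call a $K$-valued character \emph{even} if every $K$-valued irreducible character has even multiplicity in it. The inner product of two even characters is even, because all nontrivial $\Gamma$-orbits have even size.

Let $V=W\perp\langle v_0\rangle$ with $\sQ(v_0)=1$. Let $H$ be the stabilizer of $W$ in $\gO(V)$, which is $\gO(W)\times\gO(\langle v_0\rangle)$, and extend $\chi$ trivially to $H$. The induction of $\chi$ to the split group $\gO(V)$ is even, and so is its restriction to any split subgroup of $H$. Indeed, a $K$-valued irreducible character of a split group is afforded over $K$, so its restriction or induction to $H$ contains $\chi$ with even multiplicity. Mackey's formula reads
\begin{equation}\label{mackey}
\langle\Ind\chi,\Ind\chi\rangle_{\gO(V)}=1+\sum_{HgH\ne H}\langle\chi,{}^g\chi\rangle_{H\cap gHg^{-1}}.
\end{equation}
The left side is even. We reach a contradiction by showing that each term of the sum is even.

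For $g\notin H$, we have $W\cap gW=W\cap x^\perp$ for some nonzero $x\in W$. If $x$ is nonsingular, then $H\cap gHg^{-1}$ is the product of $\SO(2n-1,\F_q)$ and an elementary abelian $2$-group. It is split, so the term is even.

If $x$ is singular, we may rescale it so that $gW=E(x,v_0)W$, and take $g=E(x,v_0)$. Then $H\cap gHg^{-1}$ is the product of the stabilizer $\gO(W)_x$ and the scalars $\pm1$, and $g$ centralizes it. So the term equals $\langle\chi,\chi\rangle_{\gO(W)_x}$.

Put $x_1=x$. We have $\gO(W)_{x_1}=N_1\rtimes\gO(W_1)$, where $W_1$ is the complement of a hyperbolic plane containing $x_1$, and $N_1=\{E(x_1,v)\mid v\in W_1\}$. Fix a nontrivial additive character $\psi$ of $\F_q$. The characters of $N_1$ are $E(x_1,v)\mapsto\psi((v,y))$, for $y\in W_1$. By Clifford theory, the norm of $\chi$ on $\gO(W)_{x_1}$ is the sum, over orbit representatives $y$, of the norms of the corresponding eigenspaces as representations of $\gO(W_1)_y$. If $y=x_2$ is singular and nonzero, we repeat the process with $\gO(W_1)_{x_2}$.

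In this way the norm becomes a sum of terms $\langle\alpha,\alpha\rangle_A$ of the following kind. The group $A$ is $\gO(W_j)_y$, with $y\in W_j$ zero or nonsingular. The character $\alpha$ is that of the $\psi_U$-eigenspace of $U=N_1\cdots N_j$ in $\chi$, where $\psi_U$ is the linear character given by $x_2,\ldots,x_j,y$. The group $A$ is split, by induction or by the first paragraph. So it suffices to show that $\alpha$ is even.

For $t\in\F_p^\times$, consider the isometry which multiplies $x_i$ by $t^{j+1-i}$, acts inversely on the hyperbolic partner of $x_i$, and fixes $W_j$. These isometries form a group $D\cong\F_p^\times$ which centralizes $A$, normalizes $U$, and permutes the Galois conjugates of $\psi_U$ transitively. In particular $\alpha$ is $K$-valued.

If $\psi_U\neq{\bf 1}$, then $\Ind_U^{UD}\psi_U$ is inflated from the character of degree $p-1$ of $\F_p\rtimes\F_p^\times$, which is afforded over $\Q$. So whether or not $\psi_U$ is trivial, $\Ind_{UA}^{\gO(W)}(\psi_U\otimes\pi)$ is afforded over $K$ for every $K$-valued $\pi\in\Irr(A)$. The multiplicity of $\chi$ in it is $\langle\alpha,\pi\rangle$, which is therefore even. This contradicts \eqref{mackey}.
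\end{proof}

From now on $q$ is odd. Let $G=\Sp(X)$, where $(X,\beta)$ is a symplectic space of dimension $2n\geq 2$, and let $\CSp(X)$ be the similitude group, with multiplier $\mu$. Let $\mathbb{E}$ be a large cyclotomic field, and let $\kappa:\Gal(\mathbb{E}/\Q)\to\F_p^\times$ give the action on $p$th roots of unity. For $\Gamma\le\Gal(\mathbb{E}/\Q)$, put
$$G_\Gamma=\{(g,\gamma)\in\CSp(X)\times\Gamma\mid\mu(g)=\kappa(\gamma)\}.$$

\begin{proposition}\label{semilinear}
Suppose $\chi\in\Irr(G)$ satisfies $\gamma\circ\chi=\chi\circ\mathrm{Ad}(g)$ for all $(g,\gamma)\in G_\Gamma$. Then the $\mathbb{E}G$-module affording $\chi$ extends to an action of $G_\Gamma$, in which $(g,\gamma)$ acts by a $\gamma$-semilinear map $A(g,\gamma)$.
\end{proposition}

\begin{proof}
Let $W=X\oplus X^*$ with its split quadratic form. The stabilizer of $X$ in $\gO(W)$ is $N\rtimes\GL(X)$, where $N\cong\Lambda^2X$. The characters of $N$ are the $\psi_{\beta'}=\psi(\langle\,\cdot\,,\beta'\rangle)$, for alternating forms $\beta'$ on $X$.

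Let $\omega_\psi$ be the Weil representation of $\Sp(X\otimes W)$, restricted to $G\times\gO(W)$, see \cite{Ge77, GH16}. It is realized on the functions on $\mathrm{End}(X)$. There $G\times\GL(X)$ acts by left and right translation, and $N$ acts at the point $B$ through $\psi_{B^*\beta}$. So the $\psi_\beta$-eigenspace of $N$ is the two-sided regular representation of $G$.

Consequently, in the $\gO(W)$-module $\Theta=(\omega_\psi\otimes\chi)^G$, the $\psi_\beta$-eigenspace affords $\chi$ as a module for $\Sp(X)\le\GL(X)$. As $\chi$ is irreducible, $\Theta$ has exactly one irreducible constituent $\pi$ whose $\psi_\beta$-eigenspace is nonzero, and that eigenspace affords $\chi$.

Let $(g,\gamma)\in G_\Gamma$. The conjugate of $\omega_\psi$ by $\gamma$ is the Weil representation for the character $t\mapsto\psi(\kappa(\gamma)t)$, which is isomorphic to $\omega_\psi\circ\mathrm{Ad}(g\otimes1)$. By the hypothesis on $\chi$, the character of $\Theta$ is fixed by $\gamma$. Also $\gamma\circ\psi_\beta=\psi_{\kappa(\gamma)\beta}$ is conjugate to $\psi_\beta$ under $\GL(X)$. So $\pi$ is fixed by $\gamma$ as well.

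By Theorem \ref{main2}, $\pi$ is afforded by a module $P$ over $\mathbb{E}^\Gamma$. Regard $g$ as an element of $\GL(X)\le\gO(W)$, where it sends $\beta$ to $\mu(g)^{-1}\beta$. The operators $g\otimes\gamma$ on $P\otimes\mathbb{E}$ then preserve the $\psi_\beta$-eigenspace, and give the required action.
\end{proof}

To state the last theorem, put $q^*=(-1)^{(q-1)/2}q$, and let
$$G^+=\{r^{-1}g\mid g\in\CSp(X),\ r\in\F_{q^2},\ r^2=\mu(g)\}\le\Sp(2n,\F_{q^2}).$$
This group contains $G$ with index $2$. Let $\chi\in\Irr(G)$ and $K=\Q(\chi)$. If $\chi$ extends to a character $\chi^+$ of $G^+$, choose $y\in G^+\setminus G$ with $\chi^+(y)\ne0$, and put $c_\chi=\chi^+(y)^2$. The two extensions differ by a sign on $G^+\setminus G$. So $c_\chi\in K^\times$ and $\Q(\chi^+)=K(\sqrt{c_\chi})$, and $c_\chi$ is well defined modulo squares. If $\chi$ does not extend, put $c_\chi=1$.

In the latter case we need a result of Schaeffer Fry and Taylor: \emph{if $\chi$ is not $\CSp(X)$-invariant, then $\sqrt{q^*}\in K$.} This is trivial when $q$ is a square. Otherwise it follows from \cite[Theorem C]{ST23}, because the semisimple label of such a $\chi$ has disconnected centralizer, and hence has the eigenvalue $-1$.

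We write $(a,b)_K$ for the class of a quaternion algebra over $K$, and $\HH_p$ for the quaternion algebra over $\Q$ ramified exactly at $p$ and $\infty$.

\begin{theorem}\label{main3}
Let $q$ be odd, let $\chi\in\Irr(\Sp(2n,\F_q))$, and let $K=\Q(\chi)$. Then in $\Br(K)$,
$$[\chi]=\begin{cases}(c_\chi,q^*)_K&\text{if }\chi(-1)=\chi(1),\\ (c_\chi,q^*)_K\cdot[\HH_p\otimes K]&\text{if }\chi(-1)=-\chi(1).\end{cases}$$
In particular, if $q$ is a square, then every irreducible character of $\mathrm{PSp}(2n,\F_q)$ has Schur index $1$.
\end{theorem}

\begin{proof}
Let $\Gamma=\Gal(\mathbb{E}/K)$. For $\gamma\in\Gamma$, choose $r_\gamma\in\F_{p^2}$ with $r_\gamma^2=\kappa(\gamma)$. Put $j(\gamma)=0$ if $r_\gamma\in\F_q$, and $j(\gamma)=1$ otherwise. Then $\gamma(\sqrt{q^*})=(-1)^{j(\gamma)}\sqrt{q^*}$. Define $i(\gamma)\in\{0,1\}$ in the same way from $\sqrt{c_\chi}$.

Either $\chi$ is $\CSp(X)$-invariant, or $j=0$ and every $g$ with $(g,\gamma)\in G_\Gamma$ acts on $G$ as an inner automorphism. In both cases Proposition \ref{semilinear} applies. Let $R$ be the representation affording $\chi^+$ in the first case, and $\chi$ in the second. For $(g,\gamma)\in G_\Gamma$, define
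$$B(\gamma)=R(r_\gamma^{-1}g)^{-1}A(g,\gamma).$$
This map is independent of $g$, is $\gamma$-semilinear, and commutes with $R(G)$. Hence $[\chi]^{\pm1}$ is the class in $H^2(\Gamma,\mathbb{E}^\times)$ of the scalar cocycle $B(\gamma)B(\delta)B(\gamma\delta)^{-1}$.

In the first case, conjugating $R$ by $B(\gamma)$ gives the extension of $R|_G$ with character $\gamma\circ\chi^+$. So $B(\gamma)R(y)=(-1)^{i(\gamma)}R(y)B(\gamma)$ for $y\in G^+\setminus G$. In both cases we obtain
$$B(\gamma)B(\delta)=(-1)^{i(\gamma)j(\delta)}\,R\big(r_\gamma r_\delta r_{\gamma\delta}^{-1}\big)\,B(\gamma\delta),$$
where $r_\gamma r_\delta r_{\gamma\delta}^{-1}=\pm1$ is central in $G$.

The cocycle $(-1)^{i(\gamma)j(\delta)}$ represents $(c_\chi,q^*)_K$. The second factor is trivial if $\chi(-1)=\chi(1)$. Otherwise it is the restriction to $K$ of the cocycle of the cyclic algebra $(\Q(\zeta_p)/\Q,-1)$, since a square root $r$ of a generator of $\F_p^\times$ satisfies $r^{p-1}=-1$. This algebra is ramified at $\infty$ and split at all primes other than $p$, so its class is that of $\HH_p$. Both classes have order at most $2$, and the formula follows. If $q$ is a square then so is $q^*$, which gives the last statement.
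\end{proof}

For example, take the rational character of degree $2$ of $\Sp(2,\F_3)$. Here $G^+$ is the binary octahedral group and $c_\chi=2$. The class $(2,-3)_\Q$ is ramified at $2$ and $3$, so Theorem \ref{main3} gives the Hamilton quaternions, as expected. This also shows that the factor $(c_\chi,q^*)_K$ cannot be omitted.

\end{document}
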